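\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\T}{\mathcal T}

\begin{document}
\title{A positive formula for the root multiplicities of symmetrizable Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a counting rule without signs for the root multiplicities of an arbitrary symmetrizable Kac--Moody algebra, divisible roots included, and deduce that computing them is $\#\mathrm P$-complete. The proof inverts the Weyl--Kac denominator inside a Casimir quadric, using a reflection principle and an attractor flow.
\end{abstract}

\section{The statement}

Let $A=(a_{ij})_{1\le i,j\le\ell}$ be a symmetrizable generalized Cartan matrix and $\g$ its Kac--Moody algebra. Choose positive integers $d_i$ such that $(\alpha_i,\alpha_j)=d_ia_{ij}$ is a symmetric form on the root lattice $Q=\bigoplus\ZZ\alpha_i$. Put
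$$q(b)=\tfrac12(b,b)\in\ZZ,\qquad \langle b,\alpha_i^\vee\rangle=(b,\alpha_i)/d_i,\qquad \sigma_ib=b-\langle b,\alpha_i^\vee\rangle\alpha_i.$$
Write $|b|$ for the height of $b$, and $b\le c$ if $c-b$ lies in $Q_+=\sum\ZZ_{\ge0}\alpha_i$. An element $\beta\in Q_+$ is \emph{antidominant} if $(\beta,\alpha_i)\le0$ for all $i$, and \emph{primitive} if its coordinates are coprime. The Weyl group $W$ acts on $Q$ and on $E=\operatorname{Hom}(Q,\QQ)$. For $b\in Q$, put $b^*=(b,\cdot)\in E$.

The multiplicities $\mult\beta=\dim\g_\beta$ are determined by the denominator identity (\cite[\S10.4]{Kac})
$$R=\prod_{\beta>0}(1-X^\beta)^{\mult\beta}=\sum_{w\in W}\det(w)X^{\rho-w\rho}=\sum_{b\in Q}r_bX^b.$$
Here $r_0=1$, and $r_b=0$ outside $Q_+$. Since $(w\rho,w\rho)=(\rho,\rho)$ and $(\rho,\alpha_i)=d_i$, we have
\begin{equation}\label{casimir}
q(b)=(\rho,b)>0\quad\text{whenever } b\ne0 \text{ and } r_b\ne0.
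\end{equation}
A \emph{chain} of length $l$ is a sequence $C=(c_0<c_1<\dots<c_l)$ in $Q$. Its \emph{weight} is $\operatorname{wt}C=\prod_{j=1}^l(-r_{c_j-c_{j-1}})$. Berman and Moody \cite{BM} obtained the following formula from the logarithm of $R$.

\begin{theorem}[Berman--Moody]
For $\beta>0$, with $\operatorname{M\ddot ob}$ the M\"obius function,
$$\mult\beta=\sum_{m\mid\beta}\frac{\operatorname{M\ddot ob}(m)}{m}\sum_{C\text{ from }0\text{ to }\beta/m}\frac{\operatorname{wt}C}{\operatorname{length}C}.$$
\end{theorem}

This is an alternating sum of rational numbers. Peterson's recursion and Kang's formulas \cite{Kang} also involve signs and division. Finding a better description in indefinite type is a long-standing problem, surveyed in \cite{CFL}.

For symmetric hyperbolic matrices of rank two, Kang, Lee and Lee \cite{KLL} turned Theorem~1 into a sum over Dyck paths, in which signs remain. Tingley \cite{Tin} and Chan and Tingley \cite{CT} obtained combinatorial upper bounds in ranks two and three. They start from the fact that, in symmetric type, the multiplicity of a primitive root counts stable components of a quiver variety. The standard Lyndon words of \cite{LR} index a basis of $\g_\beta$, but they are defined by linear independence in $\g$. There are also formulas for special families of roots, such as roots of low level \cite{FF} and roots governed by chromatic polynomials \cite{VV,AKV,CSV}.

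We give an exact rule without signs for every symmetrizable $A$. It counts trees whose definition uses only the bilinear form.

\medskip
A \emph{state} is a pair $(\beta,y)\in Q_+\times E$ with $y(\beta)=q(\beta)$. A \emph{move} replaces a state with $\beta\neq0$ by an ordered list of states, its \emph{successors}. There are two kinds of move.

\medskip\noindent\textbf{Reflections.}
Suppose that $\beta$ is not antidominant. Let $i$ be the least index with $m=\langle\beta,\alpha_i^\vee\rangle>0$, and put $\kappa=y(\alpha_i)/d_i$. Form the pair
\begin{equation}\label{refl}
\begin{cases}
(\sigma_i\beta,\ \sigma_iy)&\text{if }\kappa\le0\text{ or }\kappa\ge m,\\
(\beta-(m-\kappa)\alpha_i,\ y)&\text{if }0<\kappa<m\text{ and }\kappa\in\ZZ.
\end{cases}
\end{equation}
If this pair is defined and its first member lies in $Q_+$, there is exactly one move, with this pair as its only successor. Otherwise there is no move.

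\medskip\noindent\textbf{Cuts.}
Suppose that $\beta$ is antidominant. Put $z=y-\frac12\beta^*$, so that $z(\beta)=0$. The moves are indexed by the \emph{cuts}. A cut is a sequence $0=b_0<b_1<\dots<b_k=\beta$, with $k\ge2$, such that
\begin{itemize}
\item the pieces $\beta_j=b_j-b_{j-1}$ have strictly decreasing slopes $\mu_j=z(\beta_j)/|\beta_j|$;
\item for some $t\in(0,1]$, the form $x=\frac12\beta^*+tz$ satisfies $x(b_j)=q(b_j)$ for all $j$.
\end{itemize}
The first condition gives $z(b_1)>0$, so the parameter $t$ is unique and rational. The successors are $(\beta_1,y_1),\dots,(\beta_k,y_k)$, where
\begin{equation}\label{succ}
y_j(a)=x(a)-(b_{j-1},a)-\varepsilon\bigl(z(a)-\mu_j|a|\bigr),
\qquad \varepsilon=\frac1{3D\,\|z\|\,|\beta|}.
\end{equation}
Here $D$ is the least common denominator of the $x(\alpha_i)$, and $\|z\|=\max_i|z(\alpha_i)|$. The term in $\varepsilon$ serves to break ties.

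\medskip
A direct calculation shows that the successors are states, and they have smaller height. Let $\T(\beta,y)$ be the finite set of planar rooted trees, labelled by states, in which
\begin{itemize}
\item the root is labelled $(\beta,y)$;
\item the leaves are exactly the vertices whose label has first member $0$;
\item the children of any other vertex are the successors of a move from it.
\end{itemize}
For example, a state $(k\alpha_i,y)$ with $k\geq1$ has $m=2k$ and $\kappa=k$. It moves to $(0,y)$, and so it carries exactly one tree.

Fix a primitive $\gamma\in Q_+$ and an integer $n\ge1$. Choose $\theta\in E$ with $\theta(\gamma)=0$ and
\begin{equation}\label{theta}
2|\theta(b)|>|(b,k\gamma-b)|\qquad(1\le k\le n,\quad 0\le b\le k\gamma,\quad b\notin\ZZ\gamma).
\end{equation}
For an explicit choice, put $h=n|\gamma|$ and $B=\max|(\alpha_i,\alpha_j)|$, define $\xi\in E$ by $\xi(\alpha_i)=(h^2+1)^i$, and take $\theta(b)=Bh^2\,\xi(|\gamma|b-|b|\gamma)$. This works because the coordinates of $|\gamma|b-|b|\gamma$ are at most $h^2$ in absolute value. Put
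$$\T_k=\T\bigl(k\gamma,\ \tfrac k2\gamma^*+\theta\bigr)\qquad(1\le k\le n).$$
Order the alphabet $\T_1\sqcup\dots\sqcup\T_n$ in any way, and give degree $k$ to the letters in $\T_k$. Recall that a Lyndon word is a nonempty word which is lexicographically smaller than all its nontrivial rotations.

\begin{theorem}
We have $\mult\gamma=\#\T_1$. If $(\gamma,\gamma)<0$, then $\mult(n\gamma)$ is the number of Lyndon words of total degree $n$ in the alphabet $\T_1\sqcup\dots\sqcup\T_n$.
\end{theorem}

This covers all roots of negative norm. The other roots are classical: they are real, of multiplicity one, or conjugate under $W$ to imaginary roots of affine subdiagrams, whose multiplicities are known (\cite[Proposition 5.7, Corollaries 7.4 and 8.3]{Kac}). When $\gamma$ is a root of negative norm, the Lie algebra $\bigoplus_{k\ge1}\g_{k\gamma}$ is free (\cite[Corollary 11.12]{Kac}). The theorem then says that it has $\#\T_k$ free generators in degree $k$.

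As an example, take $\ell=2$, $a_{12}=a_{21}=-3$, $d_1=d_2=1$, $\gamma=\alpha_1+\alpha_2$, $n=4$ and $\theta(\alpha_1)=-\theta(\alpha_2)=7$. Each tree is determined by the pieces of its first cut:
$$\begin{array}{ll}
\T_1:&(\alpha_1\mid\alpha_2);\\
\T_2:&(2\alpha_1\mid2\alpha_2);\\
\T_3:&(3\alpha_1\mid3\alpha_2),\quad(2\alpha_1\mid\gamma\mid2\alpha_2);\\
\T_4:&(4\alpha_1\mid4\alpha_2),\quad(3\alpha_1\mid\gamma\mid3\alpha_2),\quad(\gamma+\alpha_1\mid\gamma\mid\gamma+\alpha_2).
\end{array}$$
The multiplicities of $\gamma,2\gamma,3\gamma,4\gamma$ are therefore $1,1,3,6$. The last one appears in \cite{KLL} as $7-1$.

A standard formal meaning of ``combinatorial interpretation'' is membership in the class $\#\mathrm P$ (\cite{Pak}). Theorem~2 gives this uniformly in the Cartan matrix.

\begin{theorem}
Consider the function $(A,\beta)\mapsto\mult\beta$, where $A$ is a symmetrizable generalized Cartan matrix of any size and $\beta>0$ is written in unary. It belongs to $\#\mathrm P$, and it is $\#\mathrm P$-complete under Turing reductions.
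\end{theorem}

Theorem~2 is a counting rule rather than a closed expression. By Theorem~3, no expression valid for all $A$ can be evaluated in polynomial time unless every function in $\#\mathrm P$ can. We do not treat non-symmetrizable matrices.

\medskip
The proof of Theorem~2 compares both sides with one signed sum. Put $f_y(b)=y(b)-q(b)$, so that
\begin{equation}\label{cocycle}
f_y(b+a)=f_y(b)+f_{y-b^*}(a),\qquad f_{wy}(wb)=f_y(b).
\end{equation}
For $\beta\in Q$ with $f_y(\beta)=0$, let $s(\beta,y)$ be the total weight of the chains from $0$ to $\beta$ all of whose points satisfy $f_y\ge0$. Thus $s(0,y)=1$, and $s(\beta,y)=0$ if $\beta\notin Q_+$. The definition also makes sense for real-valued $y$. For $y=(\lambda+\rho,\cdot)$, the equation $f_y(\beta)=0$ is the Casimir condition familiar from the work of Kac and Kazhdan \cite{KK}.

When $y$ is far away, the quadric $f_y=0$ behaves like a hyperplane. A Wiener--Hopf factorization, as in the theory of random walks (\cite[Chapter XVIII]{Fel}), then relates $s$ to the multiplicities. This is done in Section~2.

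It remains to prove that $s(\beta,y)=\#\T(\beta,y)$. For antidominant $\beta$, we move $y$ along a segment to $\frac12\beta^*$, where $s$ vanishes. Along this segment, lattice points can leave the region $f_y\ge0$ but cannot enter it, and the jumps of $s$ are indexed by the cuts. This is Section~3. The idea of flowing to an attractor point and recording the splittings in a tree comes from work on BPS states and Donaldson--Thomas invariants \cite{Den,AP,AB,Moz}. The decomposition by slopes is modelled on the Harder--Narasimhan recursion \cite{Rei}.

In Section~4 we treat the other $\beta$. We group lattice points into $\alpha_i$-strings, and a reflection cancels the unwanted terms, as in the proofs of character formulas by paths (see \cite{Lit}). This gives the rule (\ref{refl}), even when $\kappa$ is not an integer. Theorem~3 is proved in Section~5.

\section{Study of $s(\beta,y)$ at infinity}

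Let $\Omega\subset Q$ contain $0$. Write $U_\Omega=\sum_{c\in Q_+}u_cX^c$, where $u_c$ is the total weight of the chains from $0$ to $c$ contained in $\Omega$.

\begin{lemma}\label{unique}
The series $U_\Omega$ is the only series $U$ supported in $\Omega\cap Q_+$ such that, for every $c\in\Omega$, the coefficient of $X^c$ in $RU$ is $\delta_{c,0}$.
\end{lemma}

\begin{proof}
The condition reads $u_c=\delta_{c,0}-\sum_{b<c}u_br_{c-b}$ for $c\in\Omega$. It determines the $u_c$ by induction on the height. The sums over chains satisfy it, as one sees by removing the last step.
\end{proof}

Let $\gamma,n,\theta$ be as in Section~1, and put $s_k=s(k\gamma,\frac k2\gamma^*+\theta)$.

\begin{proposition}\label{infinity}
If $n=1$ or $(\gamma,\gamma)<0$, then
$$\prod_{k\ge1}(1-v^k)^{\mult(k\gamma)}\equiv1-\sum_{k=1}^ns_kv^k\pmod{v^{n+1}}.$$
\end{proposition}

\begin{proof}
Let $1\le k\le n$, $y=\frac k2\gamma^*+\theta$ and $0<b<k\gamma$. Then
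$$f_y(b)=\tfrac12(b,k\gamma-b)+\theta(b).$$
If $b\notin\ZZ\gamma$, this is nonzero and has the sign of $\theta(b)$, by (\ref{theta}). If $b=j\gamma$, then $k\ge2$ and $f_y(b)=j(k-j)q(\gamma)<0$. Hence $s_k$ is the total weight of the chains from $0$ to $k\gamma$ whose intermediate points satisfy $\theta>0$. Equivalently, $-s_k$ is the coefficient of $X^{k\gamma}$ in $RU_\Omega$, where $\Omega=\{0\}\cup\{\theta>0\}$.

Write $R=R_+R_0R_-$, sorting the positive roots by the sign of $\theta$. The series $R_+^{-1}$ is supported in $\Omega$. The series $RR_+^{-1}=R_0R_-$ has constant term $1$ and is supported in $\{\theta\le0\}$. By Lemma~\ref{unique}, $U_\Omega=R_+^{-1}$. So $-s_k$ is the coefficient of $X^{k\gamma}$ in $R_0R_-$, which is its coefficient in $R_0$. Finally, by (\ref{theta}), a positive root $b\le n\gamma$ with $\theta(b)=0$ is a multiple of $\gamma$.
\end{proof}

\section{Study of $s(\beta,y)$ for antidominant $\beta$}

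In this section, $(\beta,y)$ is a state with $\beta\ne0$ antidominant. The following calculation goes back to Kac \cite{Kac80}.

\begin{lemma}\label{negative}
If $0\le b\le\beta$, then $(b,\beta-b)\le0$.
\end{lemma}

\begin{proof}
Write $\beta=\sum m_i\alpha_i$ and $b=\sum u_im_i\alpha_i$, with $0\le u_i\le1$. The identity
$$u_i(1-u_j)+u_j(1-u_i)=u_i(1-u_i)+u_j(1-u_j)+(u_i-u_j)^2$$
gives
$$(b,\beta-b)=\sum_im_iu_i(1-u_i)(\alpha_i,\beta)+\sum_{i<j}m_im_j(u_i-u_j)^2(\alpha_i,\alpha_j).$$
No term on the right is positive.
\end{proof}

Put $z=y-\frac12\beta^*$ and $x_t=\frac12\beta^*+tz$. Then
\begin{equation}\label{flow}
f_{x_t}(b)=\tfrac12(b,\beta-b)+tz(b).
\end{equation}
In particular $f_{x_t}(\beta)=0$, so that $\varphi(t)=s(\beta,x_t)$ is defined for all real $t$.

\begin{lemma}\label{steps}
On $(0,\infty)$, the function $\varphi$ is a right-continuous step function with finitely many jumps, all at rational points. It vanishes near $0$.
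\end{lemma}

\begin{proof}
Let $0\le b\le\beta$. By (\ref{flow}) and Lemma~\ref{negative}, the set of $t>0$ with $f_{x_t}(b)\ge0$ is empty, or $(0,\infty)$, or $[t_b,\infty)$ with $t_b$ rational. This gives the first assertion.

Let $b$ be the point following $0$ in a chain of nonzero weight from $0$ to $\beta$. Then $q(b)>0$ by (\ref{casimir}), and $(b,\beta)\le0$. Hence $f_{x_t}(b)=\frac12(b,\beta)-q(b)+tz(b)$ is negative for small $t$. There are finitely many such chains, so none of them contributes when $t$ is small.
\end{proof}

\begin{proposition}\label{cuts}
With the notation (\ref{succ}), we have
$$s(\beta,y)=\sum_{\text{\rm cuts}}\ \prod_{j=1}^ks(\beta_j,y_j).$$
\end{proposition}

\begin{proof}
If $z=0$, there is no cut and $\varphi$ is constant, hence zero. Suppose that $z\ne0$. By Lemma~\ref{steps},
$$s(\beta,y)=\varphi(1)=\sum_{0<t\le1}\bigl(\varphi(t)-\varphi(t^-)\bigr).$$
Fix a rational $t\in(0,1]$ and put $x=x_t$. We show that $\varphi(t)-\varphi(t^-)$ is the contribution of the cuts with parameter $t$.

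Let $C$ be a chain from $0$ to $\beta$ in $\{f_x\ge0\}$. Plot the points $(|c|,z(c))$ for those $c\in C$ with $f_x(c)=0$. Their abscissae are distinct, and they include $(0,0)$ and $(|\beta|,0)$. The endpoints and break points of their least concave majorant come from points $0=b_0<\dots<b_k=\beta$ of $C$, which we call its \emph{corners}.

We have $k=1$ if and only if $z(c)\le0$ for every $c\in C$ with $f_x(c)=0$. By (\ref{flow}), this means that $C$ lies in $\{f_{x_{t'}}\ge0\}$ for all $t'<t$ close to $t$. These chains have total weight $\varphi(t^-)$.

If $k\ge2$, the corners form a cut with parameter $t$. Fix such a cut. A chain from $0$ to $\beta$ lies in $\{f_x\ge0\}$ and has these corners if and only if it passes through all the $b_j$ and each of its points $b_{j-1}+a$, with $0\le a\le\beta_j$, satisfies one of the following conditions:
\begin{itemize}
\item $f_x(b_{j-1}+a)>0$;
\item $f_x(b_{j-1}+a)=0$ and $z(a)\le\mu_j|a|$.
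\end{itemize}
Since $f_x(b_{j-1})=0$, formulas (\ref{succ}) and (\ref{cocycle}) give
$$f_{y_j}(a)=f_x(b_{j-1}+a)-\varepsilon\bigl(z(a)-\mu_j|a|\bigr).$$
The first term lies in $\frac1D\ZZ$. The second has absolute value at most $2\varepsilon\|z\|\,|\beta|<1/D$. So one of the two conditions holds if and only if $f_{y_j}(a)\ge0$.

The chains with the given corners are therefore the concatenations, after translation, of chains counted by $s(\beta_1,y_1),\dots,s(\beta_k,y_k)$. Weights are invariant under translation and multiplicative under concatenation, and the formula follows.
\end{proof}

\section{Study of $s(\beta,y)$ under a reflection}

Fix an index $i$, and write $\alpha=\alpha_i$, $\sigma=\sigma_i$ and $d=d_i$. Factor
$$R=(1-X^\alpha)\sum_{b\in Q}r'_bX^b,$$
where the second factor is the product over the positive roots other than $\alpha$. The reflection $\sigma$ permutes these roots and preserves their multiplicities. Hence $r'_{\sigma b}=r'_b$ for all $b\in Q$. Moreover $r'_0=1$, and $r'_b=0$ outside $Q_+$.

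Let $y\in E$ be such that $\kappa=y(\alpha)/d$ is nonnegative. For $b\in Q$, put
$$\kappa(b)=\kappa-\langle b,\alpha^\vee\rangle,\qquad p(b)=\lfloor\kappa(b)\rfloor,\qquad \tau b=b+(p(b)+1)\alpha.$$
Then $\tau b=\sigma b+(\lfloor\kappa\rfloor+1)\alpha$. Thus $\tau$ is an affine involution of $Q$ with linear part $\sigma$, and $p(\tau b)=-p(b)-2$. By (\ref{cocycle}),
\begin{equation}\label{string}
f_y(b+j\alpha)=f_y(b)+dj\,(\kappa(b)-j).
\end{equation}
Put $\Omega=\{f_y\ge0\}$ and $\Omega^+=\{b\in\Omega:\kappa(b)\ge0\}$. Both sets contain $0$.

For $b\in\Omega^+$, consider the string
$$\chi_b=X^b+X^{b+\alpha}+\dots+X^{b+p(b)\alpha}.$$
It is supported in $\Omega$, by (\ref{string}). Since $(1-X^\alpha)\chi_b=X^b-X^{\tau b}$, the coefficient of $X^c$ in $R\chi_b$ is
$$M(b,c)=r'_{c-b}-r'_{c-\tau b}.$$
We have $M(b,b)=1$, and $M(b,c)=0$ unless $b\le c$. The invariance of $r'$ gives $r'_{\tau c-\tau b}=r'_{c-b}$ and $r'_{\tau c-b}=r'_{c-\tau b}$, so that
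\begin{equation}\label{anti}
M(b,\tau c)=-M(b,c).
\end{equation}
For $c\in\Omega^+$, define
$$g_y(c)=\sum\ \prod_{j=1}^l\bigl(-M(c_{j-1},c_j)\bigr).$$
The sum is over all $l\geq0$ and all sequences $0=c_0,c_1,\dots,c_l=c$ in $\Omega^+$ whose consecutive terms are distinct. Only increasing sequences contribute. So the sum is finite, and it is zero if $c\notin Q_+$. Removing the last step gives
\begin{equation}\label{inverse}
\sum_{b\in\Omega^+}g_y(b)M(b,c)=\delta_{c,0}\qquad(c\in\Omega^+).
\end{equation}

\begin{lemma}\label{fold}
Let $\kappa\ge0$, and let $\beta\in Q$ satisfy $f_y(\beta)=0$. Then
$$s(\beta,y)=\begin{cases}
g_y(\beta)&\text{if }\kappa(\beta)\ge0,\\
g_y(\beta+\kappa(\beta)\alpha)&\text{if $\kappa(\beta)$ is a negative integer},\\
0&\text{otherwise.}
\end{cases}$$
\end{lemma}

\begin{proof}
The series $U=\sum_{b\in\Omega^+}g_y(b)\chi_b$ is supported in $\Omega\cap Q_+$. We check that the coefficient of $X^c$ in $RU$ is $\delta_{c,0}$ for every $c\in\Omega$.
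\begin{itemize}
\item If $p(c)\ge0$, this is (\ref{inverse}).
\item If $p(c)=-1$, then $\tau c=c$, and the coefficient vanishes by (\ref{anti}).
\item If $p(c)\le-2$, then $j=p(c)+1$ and $\kappa(c)-j$ are both negative. By (\ref{string}), $f_y(\tau c)>f_y(c)\ge0$. Also $p(\tau c)\ge0$. Thus $\tau c$ lies in $\Omega^+$ and is not $0$. The coefficient vanishes by (\ref{anti}) and (\ref{inverse}).
\end{itemize}
Lemma~\ref{unique} now gives $U=U_\Omega$. So $s(\beta,y)$ is the sum of the $g_y(b)$ over those $b\in\Omega^+$ for which $\beta=b+j\alpha$ with $0\le j\le p(b)$.

For such a $b$, the left side of (\ref{string}) is zero and both terms on the right are nonnegative. Hence $j=0$ or $j=\kappa(b)>0$. The first case occurs exactly when $\kappa(\beta)\ge0$. In the second case $\kappa(\beta)=-j$ is a negative integer. Conversely, if $\kappa(\beta)=-j$ is a negative integer, then $b=\beta-j\alpha$ satisfies $\kappa(b)=j$ and $f_y(b)=0$, so this $b$ occurs.
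\end{proof}

\begin{lemma}\label{symmetry}
Let $\beta\in Q$ satisfy $f_y(\beta)=0$. If $\kappa\ge0$ and $\kappa(\beta)\ge0$, then $s(\beta,y)=s(\sigma\beta,\sigma y)$.
\end{lemma}

\begin{proof}
From $y(\beta)=q(\beta)$ we get $f_{\beta^*-y}(\beta-b)=f_y(b)$ for all $b$. Reversing chains by $b\mapsto\beta-b$ therefore gives
\begin{equation}\label{reverse}
s(\beta,y)=s(\beta,\beta^*-y).
\end{equation}
This identity needs no assumption on $\kappa$.

Put $\tilde y=\sigma(\beta^*-y)$ and $\iota b=\sigma(\beta-b)$, and mark with a tilde the objects attached to $\tilde y$. For all $b\in Q$, we have
$$f_{\tilde y}(\iota b)=f_y(b),\qquad\tilde\kappa(\iota b)=\kappa(b).$$
In particular $\tilde\kappa=\tilde\kappa(\iota\beta)=\kappa(\beta)\ge0$. The map $\iota$ is a bijection from $\Omega^+$ to $\tilde\Omega^+$, and it sends $\beta$ to $0$ and $0$ to $\sigma\beta$. For $b,c\in\Omega^+$,
$$\tilde M(\iota c,\iota b)=r'_{\sigma(c-b)}-r'_{\sigma(c-b)-(p(c)+1)\alpha}=r'_{c-b}-r'_{\tau c-b}=M(b,c).$$
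Applying $\iota$ to a sequence and reversing its order thus gives $g_y(\beta)=g_{\tilde y}(\sigma\beta)$. By Lemma~\ref{fold}, $s(\beta,y)=s(\sigma\beta,\tilde y)$. By (\ref{reverse}), the latter equals $s(\sigma\beta,\sigma y)$.
\end{proof}

We now allow $\kappa$ to have either sign.

\begin{proposition}\label{reflections}
Let $(\beta,y)$ be a state with $m=\langle\beta,\alpha^\vee\rangle>0$, and put $\kappa=y(\alpha)/d$. Then
$$s(\beta,y)=\begin{cases}
s(\sigma\beta,\sigma y)&\text{if }\kappa\le0\text{ or }\kappa\ge m,\\
s(\beta-(m-\kappa)\alpha,\ y)&\text{if }0<\kappa<m\text{ and }\kappa\in\ZZ,\\
0&\text{otherwise.}
\end{cases}$$
\end{proposition}

\begin{proof}
We have $\kappa(\beta)=\kappa-m$. If $\kappa\ge m$, apply Lemma~\ref{symmetry}. If $\kappa\le0$, apply it to $(\sigma\beta,\sigma y)$, for which the two numbers to be tested are $-\kappa$ and $m-\kappa$.

Suppose that $0<\kappa<m$. If $\kappa\notin\ZZ$, Lemma~\ref{fold} gives $s(\beta,y)=0$. If $\kappa\in\ZZ$, it gives $s(\beta,y)=g_y(b)$, with $b=\beta-(m-\kappa)\alpha$. As $f_y(b)=0$ and $\kappa(b)=m-\kappa>0$, the same lemma gives $g_y(b)=s(b,y)$.
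\end{proof}

\begin{proof}[End of the proof of Theorem 2]
By Propositions~\ref{cuts} and~\ref{reflections}, the value of $s$ at a state with $\beta\ne0$ is the sum, over the moves from that state, of the product of its values at the successors. The numbers $\#\T(\beta,y)$ obey the same recursion, and both functions equal $1$ when $\beta=0$. By induction on the height,
\begin{equation}\label{main}
s(\beta,y)=\#\T(\beta,y)
\end{equation}
for every state. Proposition~\ref{infinity} with $n=1$ now gives $\mult\gamma=\#\T_1$.

Suppose that $(\gamma,\gamma)<0$, and let $L_k$ be the number of Lyndon words of degree $k$. Every word is in a unique way a nonincreasing product of Lyndon words (\cite[Theorem 5.1.5]{Lot}). Hence
$$\prod_{k\ge1}(1-v^k)^{-L_k}=\Bigl(1-\sum_{k=1}^n\#\T_k\,v^k\Bigr)^{-1}.$$
By (\ref{main}) and Proposition~\ref{infinity}, the products $\prod(1-v^k)^{L_k}$ and $\prod(1-v^k)^{\mult(k\gamma)}$ agree modulo $v^{n+1}$. Their exponents therefore agree for all $k\le n$.
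\end{proof}

\section{Study of the complexity}

We prove Theorem~3. To keep the numbers occurring in the labels short, we use a theorem of Frank and Tardos \cite[Theorem 3.3]{FT}. Given $w\in\QQ^e$ and a positive integer $N$, one can compute in polynomial time a vector $\bar w\in\ZZ^e$ such that
$$\|\bar w\|_\infty\le2^{4e^3}N^{e(e+2)},\qquad \operatorname{sign}(\bar w\cdot u)=\operatorname{sign}(w\cdot u)$$
for all $u\in\ZZ^e$ with $\|u\|_1\le N-1$.

\begin{lemma}\label{short}
From a state $(\beta,y)$ one can compute in polynomial time a state $(\beta,\bar y)$ such that $s(\beta,\bar y)=s(\beta,y)$ and the bit size of $\bar y$ is bounded by a polynomial in $\ell$, $\log B$ and $|\beta|$.
\end{lemma}

\begin{proof}
Take $w=(y(\alpha_1),\dots,y(\alpha_\ell),1)$ and $N=2+|\beta|+B|\beta|^2$. Then $\bar w_{\ell+1}>0$, and we put $\bar y(\alpha_i)=\bar w_i/\bar w_{\ell+1}$. Taking $u=(b,-q(b))$, we see that $f_{\bar y}(b)$ and $f_y(b)$ have the same sign for $0\le b\le\beta$. So $(\beta,\bar y)$ is a state, and the two sums run over the same chains.
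\end{proof}

\begin{proof}[Proof of Theorem 3]
Suitable integers $d_i$ can be computed from $A$ in polynomial time.

Suppose first that $(\beta,\beta)\ge0$. Apply simple reflections which lower the height, stopping if a simple root is reached. After at most $|\beta|$ steps we have a simple root, an element outside $Q_+$, or a nonzero antidominant element. In the first two cases the multiplicity is $1$ and $0$ respectively. In the third case the norm is zero. If the support is disconnected, the multiplicity is $0$. If it is connected, it is of affine type, and the multiplicity is given by \cite[Corollaries 7.4 and 8.3]{Kac}. All this takes polynomial time.

Suppose now that $(\beta,\beta)<0$. Write $\beta=n\gamma$ with $\gamma$ primitive, and take the explicit $\theta$ of Section~1. Modify the definition of the trees by applying Lemma~\ref{short} to every successor. The induction which proved (\ref{main}) shows that this does not change the number of trees.

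A tree whose root has height $h\ge1$ has at most $2h-1$ vertices other than leaves, by induction on $h$. It is determined by its root, its shape and the first members of its labels. These data give it a unique code of polynomial length. From a proposed code one recomputes the forms $y$, starting at the root, and checks every move in polynomial time. Order the letters by their codes. Then the Lyndon words of degree $n$ also have unique codes of polynomial length, and they can be recognized in polynomial time. By Theorem~2, the function belongs to $\#\mathrm P$.

Hardness follows from known results. Let $G$ be a simple graph, and let $G'$ be obtained by joining a new vertex to all the vertices of $G$. Take the simply laced matrix $A$ with Dynkin diagram $G'$, and $\beta=\sum\alpha_i$. By \cite{VV}, $\mult\beta$ is the absolute value of the linear coefficient of the chromatic polynomial $P_{G'}(v)=vP_G(v-1)$. It therefore equals $|P_G(-1)|$, which is the number of acyclic orientations of $G$ (\cite{Sta}). Counting these is $\#\mathrm P$-complete (\cite{Lin}).
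\end{proof}

\end{document}
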